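\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
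\DeclareMathOperator{\vol}{vol}

\title{Hecke Modifications of Instantons and\\ Quantum Differential Equations for Singular Slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a simply-laced group $G$, the equivariant intersection cohomology of the Uhlenbeck spaces of framed $G$-bundles is a Verma module over the $\cW$-algebra. We prove that Hecke modification along a line, by any fundamental coweight, acts on this module as a degenerate vertex operator. This establishes the AGT correspondence for these surface defects in pure gauge theory of every ADE type. Chains of modifications of the trivial bundle are rational curves in convolution varieties of the affine Grassmannian. The operators therefore give curve counts in slices which have no symplectic resolution, and we show that these counts obey the trigonometric Knizhnik--Zamolodchikov equation. No coweight is assumed to be minuscule, and type $E_8$ is included.
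\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $G$ be a simple group of type ADE. To fundamental coweights $\underline\lambda=(\lambda_1,\dots,\lambda_l)$ and a dominant coweight $\mu$ one attaches a partial resolution $\Gr^{\underline\lambda}_\mu$ of a slice of the affine Grassmannian. It is smooth when all $\lambda_k$ are minuscule. In that case I.~Danilenko \cite{Da} computed its quantum connection and found the trigonometric Knizhnik--Zamolodchikov (KZ) connection, which is the starting point of M.~Aganagic's approach to link homology \cite{A}. Two questions remain. Why does conformal field theory appear at all? And what happens for the other fundamental coweights, where the variety is usually singular and Gromov--Witten theory is not available? For $E_8$ there are no minuscule coweights.

We approach both questions through gauge theory. A rational curve in $\Gr^{\underline\lambda}_\mu$ is a chain of $G$-bundles on a surface, each obtained from the previous one by a Hecke modification along a line. A.~Braverman, M.~Finkelberg and H.~Nakajima \cite{BFN} showed that the intersection cohomology of the moduli spaces of such bundles is a Verma module over the principal $\cW$-algebra. For $SU(2)$, Alday, Gaiotto, Gukov, Tachikawa and Verlinde \cite{AGGTV} predicted that a defect along a line corresponds to a degenerate field. Our main result proves this for the Hecke defects of every ADE group. The KZ equation then appears as the equation for a correlation function.

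In type $A$ the moduli spaces have smooth resolutions, and related results are known. The rank one case goes back to Grojnowski \cite{Gro} and Nakajima \cite{Na}. Ext operators were identified with vertex operators by Carlsson and Okounkov \cite{CO} in rank one and by Negu\c t \cite{Ne} in rank two. Differential equations for surface defects were derived from $qq$-characters in \cite{Nek}, and the relation of defects to Hecke operators was studied in \cite{JLN}. These methods depend on the ADHM construction, which is not available for exceptional groups. Our only explicit computation is for $PGL_2$.

\subsection{Overview of the main results}

\subsubsection{Hecke operators}

Let $\U^d$ be the Uhlenbeck space of framed $G$-bundles of instanton number $d$ on the plane with coordinates $x,y$. The equivariant parameters are $a\in\h$ and the weights $\ep_1,\ep_2$ of the functions $x,y$. Put
\[
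\kappa=-\frac{\ep_1}{\ep_2},\qquad \Lambda=\frac{a}{\ep_2}-\rho,\qquad
M(\Lambda)=\bigoplus_d M^d(\Lambda)=\bigoplus_d IH^*_T(\U^d)_{loc}.
\]
Stable envelopes identify $M(\Lambda)$ with a Fock space for operators $b_n(\xi)$, $\xi\in\h$, which satisfy
\begin{equation}\label{heis}
[b_m(\xi),b_n(\eta)]=\kappa m(\xi,\eta)\delta_{m,-n}.
\end{equation}

Fix a fundamental coweight $\lambda$ and an element $\nu\in W\lambda$ of its Weyl orbit. Let $\cH^{d',d}_\nu\subset\U^{d'}\times\U^d$ consist of the pairs of bundles related by a modification of type $\lambda$ along $y=0$ which equals $y^\nu$ at $x=\infty$. Its closure has a canonical class in intersection cohomology. This class is the kernel of an operator $\sH^{d',d}_\nu\colon M^d(\Lambda)\to M^{d'}(\Lambda+\nu)$.

\begin{theorem}\label{thmA}
There is a sign $\varsigma$, depending only on $G$ and $\lambda$, such that
\[
\sH_\nu(z)=\sum_{d',d}(\varsigma z)^{d'-d}\,\sH^{d',d}_\nu
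\]
is the degenerate field of type $\lambda$ from $M(\Lambda)$ to $M(\Lambda+\nu)$ with vacuum coefficient $1$. For $\nu=\lambda$ it equals
\begin{equation}\label{vertex}
E_\lambda(z)=\exp\Big(\frac1\kappa\sum_{n>0}\frac{z^n}{n}b_{-n}(\lambda)\Big)
\exp\Big(-\frac1\kappa\sum_{n>0}\frac{z^{-n}}{n}b_n(\lambda)\Big).
\end{equation}
\end{theorem}

Degenerate fields are defined in Section~\ref{secStab}. The matrix element of $\sH_\nu^{d',d}$ between $[\U^{d'}]$ and $[\U^d]$ is the equivariant volume of $\overline{\cH}{}^{d',d}_\nu$, and the classes $[\U^d]$ form a Whittaker vector. So the partition function with a Hecke defect is the conformal block with one degenerate field between two Whittaker vectors.

\subsubsection{Curves in singular slices}

Let $\Gr^{\underline\lambda}$ be the convolution of the Schubert varieties $\overline{\Gr}{}^{\lambda_k}$. Its smooth torus-fixed points are the sequences $p=(\nu_1,\dots,\nu_l)$ with $\nu_k\in W\lambda_k$. Consider a chain $\cP_0,\dots,\cP_l$ with $\cP_0$ trivial and $(\cP_k,\cP_{k-1})\in\cH_{\nu_k}$. This is the same as a map from $\PP^1$ to the smooth locus of $\Gr^{\underline\lambda}$ which sends $\infty$ to $p$, and the instanton numbers are its degrees. We count such curves by the series
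\[
Z_p(z;q)=\sum_{d\ge0}q^d\int_{\U^d}\sH_{\nu_l}(z_l)\cdots\sH_{\nu_1}(z_1)|0\rangle .
\]
Setting $q=0$ keeps the curves contracted by the convolution map. These are the curves in $\Gr^{\underline\lambda}_\mu$, where $\mu=\sum\nu_k$.

Let $V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_l}$ and let $v^-\in V$ be the lowest vector. The rest of the notation is listed in Section~\ref{secNot}.

\begin{theorem}\label{thmB}
\leavevmode
\begin{enumerate}
\item There is a nonzero $c\in\CC(\ep_1,\ep_2)$, depending only on $G$, with the following property. For $t=cq$ the system
\begin{equation}\label{big}
\kappa z_k\frac{\partial\psi}{\partial z_k}=\psi\circ\Big(\Lambda^{(k)}+e^{(k)}+tz_kf_\theta^{(k)}
-\sum_{\alpha>0}f_\alpha e_\alpha^{(k)}+\sum_{m\ne k}\frac{z_k\Omega^{km}}{z_k-z_m}\Big)
\end{equation}
has a $V^*$-valued formal solution $\psi_p$ such that $\psi_p(v^-)$ is $Z_p(z;q)$ times a product of powers of the $z_k$.
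\item Up to a product of powers of the $z_k$, the series $Z_p(z;0)$ is the value of a covector on the weight space $V[\mu]$, independent of $p$ and $z$, on a solution of the trigonometric KZ equation
\begin{equation}\label{KZ}
\kappa z_k\frac{\partial\Psi}{\partial z_k}=\Big(\big(\Lambda+\rho+\tfrac{\mu}{2}\big)^{(k)}
+\sum_{m\neq k}\frac{z_k\Omega_+^{km}+z_m\Omega_-^{km}}{z_k-z_m}\Big)\Psi .
\end{equation}
\end{enumerate}
\end{theorem}

For minuscule $\lambda_k$, equation \eqref{KZ} is the equation found in \cite{Da}, with $\hbar=1/\kappa$. For $l=1$, the coefficients of $Z_p$ are the equivariant volumes of the spaces of based maps $\PP^1\to\Gr^\lambda$, as in Braverman's description of the $J$-function of a flag variety \cite{Br}. In this case \eqref{big} is a deformation of the Frenkel--Gross connection \cite{FG} in $V_\lambda$. Lam and Templier \cite{LT} identified that connection with the quantum connection of $\Gr^\lambda$ for minuscule $\lambda$.

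Two limitations should be stated. The base point $p$ has to be a smooth point. Also, our counts use the Uhlenbeck compactification. In the minuscule case we prove that they satisfy the equation of \cite{Da}, but we do not compare them geometrically with counts of stable maps.

The proof of Theorem~\ref{thmA} takes two ideas from earlier work. One is the principle of Maulik and Okounkov \cite{MO} that suitable middle-dimensional correspondences commute with stable envelopes. The other is the reduction to $SL_2$ in \cite{BFN}. The new steps are a support estimate for the Hecke correspondences and a rigidity lemma which recovers an operator on a Fock space from its rank one reductions. The passage from KZ solutions to degenerate conformal blocks by Drinfeld--Sokolov reduction is an old idea \cite{FGPP}; see also \cite{AFO}.

\subsection{Structure}

Section~\ref{sec2} constructs the Hecke operators and recalls the results of \cite{BFN} that we use. Theorem~\ref{thmA} is proved in Section~\ref{sec3} and Theorem~\ref{thmB} in Section~\ref{sec4}. Appendix~\ref{app} contains the rigidity lemma.

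\section{Instantons and Hecke modifications}\label{sec2}

\subsection{Notation}\label{secNot}

\begin{itemize}
\item $G\supset B\supset A$ are an adjoint simple group of type ADE, a Borel subgroup and a maximal torus. Their Lie algebras are $\g\supset\mathfrak b\supset\h$.
\item The invariant form with $(\alpha,\alpha)=2$ identifies weights with coweights, and $\g$ with its Langlands dual.
\item $\alpha_j$ are the simple roots, $\theta$ is the highest root and $h$ is the Coxeter number. We write $\lambda=\omega_i$, so that $(\lambda,\alpha_j)=\delta_{ij}$.
\item The root vectors satisfy $(e_\alpha,f_\alpha)=1$, and $e=\sum_je_{\alpha_j}$.
\item $\Omega=\Omega_++\Omega_-$ is the Casimir tensor. Here $\Omega_+=\frac12\Omega_0+\sum_{\alpha>0}e_\alpha\otimes f_\alpha$, where $\Omega_0$ is the Cartan part.
\item Superscripts indicate tensor factors. An element of $\g$ with no superscript acts diagonally.
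\item $\Gr=G((y))/G[[y]]$, and $\Gr^\lambda$ is the $G[[y]]$-orbit of $y^\lambda$.
\item $S=\PP^1\times\PP^1$ has coordinates $x,y$. We put $D=\{x=\infty\}\cup\{y=\infty\}$ and $\ell=\{y=0\}$.
\item $T=A\times(\CC^*)^2$ and $\FF=\CC(a,\ep_1,\ep_2)$. The subscript $loc$ means extension of scalars to $\FF$.
\end{itemize}

\subsection{Uhlenbeck spaces}

We recall some facts from \cite{BFG} and \cite[\S2]{BFN}. The moduli space $\Bun^d$ of $G$-bundles on $S$ of instanton number $d$, trivialized along $D$, is smooth and symplectic of dimension $2hd$. It is dense in the affine variety
\[
\U^d=\bigsqcup_{m+|\pi|=d}\Bun^m\times S_\pi\Aff^2 .
\]
Here $S_\pi\Aff^2$ consists of the zero-cycles whose multiplicities form the partition $\pi$. We write points of $\U^d$ as $(\cP,c)$. The complex $\IC(\U^d)$ is constructible for this stratification, and its stalks lie in even degrees.

The adjoint representation gives a finite map $(\cP,c)\mapsto(\ad\cP,2hc)$ to an Uhlenbeck space of $SL(\g)$. The moduli space of framed torsion-free sheaves is projective over the latter. So after a finite base change, a germ of a curve $(\cP_t,c_t)$ in $\U^d$ lifts to a flat family $\cE_t$ of framed torsion-free sheaves with
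\begin{equation}\label{lift}
\cE_t^{\vee\vee}=\ad\cP_t,\qquad [\cE_t^{\vee\vee}/\cE_t]=2hc_t .
\end{equation}

A framed bundle is trivial on all but finitely many lines $y=\mathrm{const}$. On these lines the framing at $x=\infty$ extends uniquely to a trivialization $\tau$. The lines $x=\mathrm{const}$ give a second trivialization $\sigma$. Write $\sigma=\tau g$. The rational map $g\colon S\dashrightarrow G$ is regular near $(\infty,\infty)$ and equals $1$ on $D$. It determines $\cP$, because the domains of $\sigma$ and $\tau$ cover the complement of a finite set. The construction also applies to the families \eqref{lift}, so $g$ varies regularly along curves in $\U^d$. An element $(u,s_1,s_2)\in T$ replaces $g$ by $u\,g(s_1x,s_2y)\,u^{-1}$.

\subsection{Hecke correspondences}

For two framed bundles define a rational isomorphism $\phi\colon\cP\dashrightarrow\cP'$ by $\phi(\tau)=\tau'y^{-\nu}$. In the frames $\sigma,\sigma'$ its matrix is
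\begin{equation}\label{phi}
\varphi=g'^{-1}y^{-\nu}g .
\end{equation}
Suppose that $\phi$ is an isomorphism over $y\ne0,\infty$. Then the restriction of $\phi^{-1}$ to a vertical disc at a point of $\ell$ defines a $G[[y]]$-orbit in $\Gr$. Let $\cH^+_\nu$ consist of the pairs $(\cP',\cP)$ for which all these orbits lie in $\overline{\Gr}{}^\lambda$. Let $\cH_\nu\subset\cH_\nu^+$ be the open part where they all equal $\Gr^\lambda$. Superscripts $d',d$ record the instanton numbers.

Equivalently, a point of $\cH^+_\nu$ is a bundle $\cP$ with a section $s$ of the associated $\overline{\Gr}{}^\lambda$-bundle over $\ell$ such that $s(\infty)=y^\nu$. To recover $\cP'$, modify $\cP$ by $s$ along $\ell$ and declare the frame $\tau y^\nu$ to be regular along $y=\infty$. This description defines the scheme structure. The map $\cH_\nu^+\to\Bun^{d'}\times\Bun^d$ is a monomorphism, since the pair of bundles determines $\phi$.

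By \eqref{phi}, $\cH_\nu$ is $T$-invariant if on the first factor we replace $a$ by $a+\ep_2\nu$, that is, $\Lambda$ by $\Lambda+\nu$. We always use this action.

\begin{proposition}\label{dim}
In degree $(d',d)$, the space $\cH_\nu$ is smooth of dimension $h(d+d')$, and $\dim\cH^+_\nu\le h(d+d')$.
\end{proposition}

\begin{proof}
Take a $G[[y]]$-equivariant resolution $R\to\overline{\Gr}{}^\lambda$ which is an isomorphism over $\Gr^\lambda$. The action factors through $G(\CC[y]/y^N)$ for some $N$. A section $s$ lifts uniquely to a section $\tilde s$ of the associated $R$-bundle. Let $\mathcal N$ be the normal bundle of $\tilde s$. For fixed $\cP$, the deformations and obstructions of $\tilde s$ are $H^0$ and $H^1$ of $\mathcal N(-1)$. Deformations of $\cP$ map to the obstructions by
\[
H^1(S,\ad\cP(-D))\to H^1\big(\ad\cP(-D)|_{N\ell}\big)\to H^1(\ell,\mathcal N(-1)).
\]
The second arrow is onto, because the action map $\ad\cP|_{N\ell}\to\mathcal N$ is generically onto. The cokernel of the first lies in $H^2(\ad\cP(-D-N\ell))=H^0(\ad\cP(N\ell-D))^*$. This group vanishes, as one sees by restricting to general horizontal lines. So the space of pairs $(\cP,\tilde s)$ is smooth of dimension $2hd+\deg\mathcal N$.

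A point of $\Gr$ gives a lattice $L'\subset\g((y))$. Put $L=\g[[y]]$, and let $\mathcal D$ be the determinant line bundle, with fibre $\det(L/L\cap L')\otimes\det(L'/L\cap L')^{-1}$. The first quotient is the tangent space to the orbit, and the second is its dual under the residue pairing. Thus $\mathcal D\cong K^{-2}$ equivariantly on $\Gr^\lambda$. This extends to $\overline{\Gr}{}^\lambda$, which has canonical Gorenstein singularities because its transversal slices have symplectic singularities \cite{KWWY}. The section $\tilde s$ is not contained in the exceptional divisor. Therefore
\[
2\deg\mathcal N\le\deg s^*\mathcal D=\chi(\ad\cP(-D))-\chi(\ad\cP'(-D))=2h(d'-d),
\]
with equality on $\cH_\nu$. The modification along $y=\infty$ does not affect the Euler characteristics, since its graded pieces are copies of $\mathcal O_{\PP^1}(-1)$.
\end{proof}

Let $\Xi\subset\U^{d'}\times\U^d$ be the set of points $((\cP',c'),(\cP,c))$ such that $(\cP',\cP)\in\cH_\nu^+$ and $c'=c$ away from $\ell$.

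\begin{proposition}\label{closure}
The map $\cH^+_\nu\to\Bun^{d'}\times\Bun^d$ is a closed embedding, and $\overline{\cH}_\nu\subset\Xi$.
\end{proposition}

\begin{proof}
Take a germ of a smooth curve $(C,0)$ mapping to $\U^{d'}\times\U^d$, with $C\setminus0$ mapping to $\cH_\nu^+$. Lift it to families $\cE',\cE$ as in \eqref{lift}. These sheaves on $S\times C$ are locally free outside a finite set. At the remaining points they have depth at least $2$, because their special fibres are torsion-free.

The frames $\tau,\tau'$ exist in the family. So $\phi$ is an isomorphism at the generic point of $S\times0$, as well as over $\PP^1\times\CC^*\times(C\setminus0)$. By the Hartogs principle it is an isomorphism $\cE\to\cE'$ over all of $\PP^1\times\CC^*\times C$. Hence $\phi_0$ is an isomorphism $\cP_0\to\cP_0'$ over $y\ne0,\infty$, and $c_0=c_0'$ away from $\ell$.

For general $x$, the point of $\Gr$ defined by $\varphi^{-1}$ depends regularly on the point of $C$. Its limit lies in $\overline{\Gr}{}^\lambda$, so $(\cP_0',\cP_0)\in\cH_\nu^+$. This proves the second claim. It also shows that the monomorphism in the first claim is proper.
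\end{proof}

\subsection{Classes in intersection cohomology}

Call a subset of a stratified variety \emph{thin} if it meets every stratum in at most half of the dimension of that stratum. The pairs of zero-cycles which agree away from $\ell$ form a thin subset of $S^{m'}\Aff^2\times S^m\Aff^2$. Together with Proposition~\ref{dim}, this shows that $\Xi$ is thin.

\begin{lemma}\label{thin}
Let $Y$ be a $T$-variety with invariant even-dimensional strata. Let $\cK=\IC(Y_0,\mathcal L)$ be the equivariant intersection complex of a local system on a stratum $Y_0$. Assume that $\cK$ is constructible and has costalks in even degrees. Then for every closed invariant thin subset $Z$, restriction gives an isomorphism
\[
H^0_{T,Z}(Y,\cK)\cong H^{BM}_{\dim_\CC Y_0}(Z\cap Y_0,\mathcal L).
\]
\end{lemma}

\begin{proof}
Let $Y_1\neq Y_0$ be a stratum of complex dimension $n$. By the cosupport condition and parity, the $!$-restriction of $\cK$ to $Y_1$ lies in degrees at least $2-n$. The set $Z\cap Y_1$ has real codimension at least $n$. So $Y_1$ contributes to $H^k_Z(Y,\cK)$ only for $k\ge2$. The stratum $Y_0$ contributes $H^{BM}_{\dim Y_0-k}(Z\cap Y_0,\mathcal L)$, which vanishes for $k<0$. This proves the non-equivariant statement. Since there is no cohomology in negative degrees, the equivariant group in degree $0$ is the same.
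\end{proof}

Thus $[\cH_\nu^{d',d}]$ extends uniquely to a class with coefficients in $\IC(\U^{d'}\times\U^d)$ supported on $\overline{\cH}_\nu$. It gives an element of $M^{d'}(\Lambda+\nu)\otimes M^d(\Lambda)$. We define $\sH_\nu^{d',d}$ by contracting the second factor with the intersection pairing. The pairing is taken with complex orientations, so that the diagonal acts as the identity.

\subsection{Stable envelopes and the $\cW$-algebra}\label{secStab}

Let $P\supset B$ be a parabolic subgroup with Levi subgroup $L$ and opposite $P_-$. A general dominant cocharacter of the centre of $L$ has a fixed set $\U_L$, an attracting set $\U_P$ and a repelling set $\U_{P_-}$ in $\U^d$. Since $g$ varies regularly along curves, it takes values in $P$ at points of $\U_P$, and in $P_-$ at points of $\U_{P_-}$.

Let $\cK_P$ be the hyperbolic restriction of $\IC(\U^d)$: take the $!$-restriction to $\U_P$ and then the $*$-restriction to $\U_L$. By Braden's theorem \cite{Bra} it is also the $!$-restriction to $\U_L$ of the $*$-restriction to $\U_{P_-}$. Hence $\cK_P$ and $\cK_{P_-}$ are Verdier dual. Forgetting supports gives an isomorphism
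\[
\Stab_P\colon H^*_T(\U_L,\cK_P)_{loc}=H^*_{T,\U_P}(\U^d,\IC)_{loc}\longrightarrow M^d(\Lambda).
\]
Its inverse is adjoint to $\Stab_{P_-}$. If the restriction of a class $\gamma$ to $\U_{P_-}$ comes from a class $\gamma_0$ supported on $\U_L$, then $\gamma_0=\Stab_P^{-1}\gamma$.

Let $F_\eta$ be the Fock module of \eqref{heis} with $b_0(\xi)=(\xi,\eta)$. The principal $\cW$-algebra of level $\kappa-h$ is the subalgebra $\cW\subset F_0$ annihilated by the screening operators $F_0\to F_{-\alpha_j}$. It has generators $W^{(1)},\dots,W^{(r)}$, where $r=\dim\h$. The last has conformal weight $h$ and the others have smaller weights.

\begin{theorem}[{\cite[Theorem 1.4.1 and \S\S4--6]{BFN}}]\label{BFN}
Let $P_j$ be the minimal parabolic subgroup of the root $\alpha_j$, with Levi subgroup $L_j$.
\begin{enumerate}
\item The set $\U^d_{L_j}$ is homeomorphic to $\U^d_{SL_2}$, and
\[
\cK_{P_j}=\bigoplus_{m+n=d}\mathrm{add}_*\big(\IC(\U^m_{SL_2})\boxtimes\mathcal G_j^n\big).
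\]
Here $\mathrm{add}$ adds a zero-cycle, $\mathcal G^0_j=\CC$, and $\mathcal G_j^n$ is a sum of intersection complexes of strata of $S^n\Aff^2$. Their local systems become trivial when the points of the cycle are ordered.
\item The map $\Stab_B$ identifies $M(\Lambda)$ with $F=F_{\Lambda+\kappa\rho}$, with operators $b_n$, $n\neq0$, independent of $a$. It factors through $\Stab_{P_j}$. The decomposition in (1) becomes the decomposition $F=F^j\otimes F^{j\perp}$ given by $\h=\CC\alpha_j\oplus\alpha_j^\perp$. The identification of the first factor is the one for the group $SL_2$, up to a polarization sign $(\pm1)^m$ in degree $m$.
\item The resulting action of $\cW$ commutes with the Weyl group and makes $M(\Lambda)$ an irreducible Verma module.
\item For $n>0$ one has $\int_{\U^d}\circ\,W^{(k)}_{-n}=0$, except that $\int_{\U^d}\circ\,W^{(r)}_{-1}=\pm c_0\int_{\U^{d-1}}$. Here $c_0\in\CC(\ep_1,\ep_2)$ is nonzero and independent of $d$.
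\end{enumerate}
\end{theorem}

In the notation of \cite{BFN}, $b_n(\alpha_j)=\ep_1P^j_n$. Our level differs from theirs by the exchange of $\ep_1$ and $\ep_2$, which is Feigin--Frenkel duality. Part (4) is their Whittaker condition, transposed by the intersection pairing. Its sign is left undetermined in \cite{BFN}. We show in Section~\ref{secId} that it does not depend on $d$.

Let $\mathbb L_\lambda\subset F_\lambda$ be the $\cW$-submodule generated by the highest vector $|\lambda\rangle$. It is irreducible, and it is the Drinfeld--Sokolov reduction of the Weyl module $\mathbb V_\lambda$ \cite{AF}. A \emph{degenerate field of type} $\lambda$ from $M$ to $M'$ is, up to a power of $z$, the value on $|\lambda\rangle$ of an intertwining operator $\mathbb L_\lambda\otimes M\to M'\{z\}$. The operator $E_\lambda(z)\colon F_\eta\to F_{\eta+\lambda}$ is an example, because it comes from an intertwining operator of Fock modules.

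\section{Computation of the Hecke operators}\label{sec3}

Until Section~\ref{secGen} we take $\nu=\lambda$, and we regard $\sH_\lambda=\sum\sH^{d',d}_\lambda$ as an operator on $F$.

\subsection{Reduction to rank 1}

\begin{lemma}\label{support}
For every $P\supset B$, the set $\Xi\cap(\U_{P_-}\times\U_P)$ is contained in $\U_L\times\U_L$.
\end{lemma}

\begin{proof}
Take a point of the intersection and fix a general $x$. Write $g'^{-1}=u_-l'$ and $g=lu_+$, where $l,l'\in L$ and $u_+,u_-$ lie in the unipotent radicals of $P,P_-$. All four factors are rational functions of $y$ equal to $1$ at $y=\infty$.

Choose an irreducible representation of $G$, with highest weight $\eta$ and highest vector $v$, such that $P$ is the stabilizer of $\CC v$. In this representation $\varphi$ is regular on $\CC^*$ and has a pole of order at most $(\eta,\lambda)$ at $0$. Therefore
\[
y^{(\eta,\lambda)}\varphi\,v=\eta(l'l)\,u_-v
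\]
is a polynomial in $y$. Its value at infinity is $v$, so it is constant and $u_-=1$. The same argument with the covector dual to $v$ gives $u_+=1$. Hence $g$ and $g'$ take values in $L$, and the point is fixed.
\end{proof}

Restrict the class of $\cH_\lambda$ to $\U_{P_-}\times\U_P$. By the lemma we get a class
\begin{equation}\label{gamma}
\gamma_P\in H^0_{T,Z}(\U_L\times\U_L,\ \cK_P\boxtimes\cK_{P_-}),
\qquad Z=\overline{\cH}_\lambda\cap(\U_L\times\U_L).
\end{equation}
It is the kernel of $\Stab_P^{-1}\sH_\lambda\Stab_P$. For $P=B$ the set $Z$ is thin in $S^{d'}\Aff^2\times S^d\Aff^2$, on which $A$ acts trivially. By Lemma~\ref{thin}, $\gamma_B$ comes from $T/A$-equivariant cohomology. So \emph{the operator $\sH_\lambda$ on $F$ is independent of $a$.}

Now let $P=P_j$. Denote by $\cH_j^{m',m}\subset\Bun^{m'}_{SL_2}\times\Bun^m_{SL_2}$ the set of pairs of $L_j$-bundles which lie in $\cH^+_\lambda$. At each point of $\ell$, the relative position of such a pair is an $L_j$-dominant coweight $\lambda+k\alpha_j$ which is a weight of $V_\lambda$. Since $(\lambda,\alpha_j)\le1$, dominance gives $k\ge0$, and hence $k=0$. It follows that $\cH_j\subset\cH_\lambda$, and that
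\begin{itemize}
\item for $j\ne i$, $\cH_j$ is the diagonal;
\item $\cH_i$ is the Hecke correspondence of $PGL_2$.
\end{itemize}
In both cases $\cH_j^{m',m}$ is empty or irreducible of dimension $2(m+m')$. For $j=i$ this holds because it is open in an affine Laumon space; see Section~\ref{secRank1}. In particular $Z$ is thin in $\U_{L_j}\times\U_{L_j}$. Let $\sH_j^{m',m}$ be the operator on $F^j$ defined by $\cH_j^{m',m}$.

\begin{proposition}\label{levi}
For every $j$ there are operators $C_j^{m',m}$ on $F^{j\perp}$, with vacuum coefficient $1$, such that
\[
\sH_\lambda=\sum_{m',m}\sH_j^{m',m}\otimes C_j^{m',m}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{BFN}(1), $\cK_{P_j}\boxtimes\cK_{P_{j,-}}$ is a sum of intersection complexes of local systems $\mathcal L$ on strata
\[
Y_0=\Bun_{SL_2}^{m'}\times\Bun^m_{SL_2}\times S_{\pi'}\Aff^2\times S_\pi\Aff^2,
\]
with $\mathcal L$ pulled back from the last two factors. These complexes have even stalks and costalks, being summands of finite direct images of complexes with this property.

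Let $\Delta\subset S_{\pi'}\Aff^2\times S_\pi\Aff^2$ be the set of pairs which agree away from $\ell$. Then $Z\cap Y_0\subset\cH_j^{m',m}\times\Delta$. The first factor is irreducible and both are thin. So the component of $\gamma_{P_j}$ in our summand restricts on $Y_0$ to $[\cH_j^{m',m}]\boxtimes C$, for some middle-dimensional class $C\in H^{BM}_*(\Delta,\mathcal L)$. Extend both factors by Lemma~\ref{thin}. The product of the extensions has thin support and the correct restriction to $Y_0$. By the same lemma it equals the component of $\gamma_{P_j}$. Summing over all summands gives the formula.

The vacuum coefficient corresponds to empty $\pi$ and $\pi'$. It is the multiplicity of $\cH_j$ in the intersection of $\cH_\lambda$ with $\U_{P_{j,-}}\times\U_{P_j}$, taken in the smooth variety $\Bun^{m'}\times\Bun^m$. We show that this intersection is transverse.

Fix a point of $\cH_j$ and decompose the tangent spaces under the cocharacter which defines $P_j$. The kernel of the second projection on $T\cH_\lambda$ is $H^0(\mathcal N(-1))$. Its weights occur in $T_{y^\lambda}\Gr^\lambda$, so they are nonnegative. Exchanging $\cP$ and $\cP'$ replaces $\lambda$ by $-\lambda$, so the kernel of the first projection has nonpositive weights. On the other hand, a tangent vector to $\U_{P_{j,-}}\times\U_{P_j}$ is killed by the first projection if its weight is positive, and by the second if its weight is negative. Hence the two tangent spaces meet exactly in $T\cH_j$. The attracting and repelling sets in $\Bun^m$ have dimension $(h+2)m$. So the expected dimension of the intersection is $2(m+m')=\dim\cH_j$, as required.
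\end{proof}

\subsection{The rank 1 case}\label{secRank1}

Let $G=PGL_2$. We regard framed bundles as vector bundles of rank two and lift $y^\lambda$ to $\mathrm{diag}(y,1)$. Let $\widetilde\U^d\to\U^d$ be the resolution by framed torsion-free sheaves. Its $A$-fixed points are sums $I_1\oplus I_2$ of ideals of colengths $n_1,n_2$. On the attracting set $I_1$ is the subsheaf.

For $n>0$ let $P_{-n}$ be Nakajima's creation operator of the class $[\Aff^2]$ on the cohomology of Hilbert schemes. Put $P_n=(-1)^nP_{-n}^t$, so that $[P_n,P_{-n}]=-n/\ep_1\ep_2$. We recall the explicit form of Theorem~\ref{BFN}(2) from \cite[Ch.~12]{MO} and \cite[\S5]{BFN}. The stable envelope identifies $\bigoplus_d H^*_T(\widetilde\U^d)_{loc}$ with a product of two Fock spaces. Its polarization differs from the complex orientation by $(-1)^{n_2}$, up to a factor $(\pm1)^d$. The subspace $M(\Lambda)$ is generated from the vacuum by
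\[
b_n(\alpha)=\ep_1\big(P_n^{(1)}-P_n^{(2)}\big).
\]
The other summands of the decomposition theorem span the images of the operators $P^{(1)}_{-n}+P^{(2)}_{-n}$.

\begin{proposition}\label{rank1}
For $G=PGL_2$ one has $\sum z^{d'-d}\,\sH_\lambda^{d',d}=E_\lambda(\pm z)$.
\end{proposition}

\begin{proof}
Let $\widetilde\cH$ be the affine Laumon space of framed torsion-free sheaves $\cE',\cE$ with $y\cE\subset\phi^{-1}\cE'\subset\cE$ over $y\neq\infty$. It is a smooth irreducible chainsaw quiver variety of dimension $2(d+d')$ \cite{FR}, and $\cH_\lambda$ is its locally free part. The Hartogs argument of Proposition~\ref{closure} shows that it is closed in $Y=\widetilde\U^{d'}\times\widetilde\U^d$. By Lemma~\ref{thin}, the component of $[\widetilde\cH]$ in $\IC(\U^{d'}\times\U^d)$ is the class of $\cH_\lambda$. Since $\sH_\lambda$ is independent of $a$, it suffices to compute the operator $[\widetilde\cH]$ in the stable bases as $a\to\infty$.

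Up to trivial weights, the tangent space of the chainsaw variety at an $A$-fixed point is
\[
\sum_{k\in\mathbb Z/2}\big(\Hom(W_{k-1},V_k)+\Hom(V_k,W_k)\big)
\]
as a representation of $A$. Here $W_k$ are the two framing lines and the spaces $V_k$ have dimensions $d'$ and $d$. Each weight vector of $V_k$ has the weight of $W_k$ or of $W_{k-1}$. In either case it contributes exactly one nonzero weight, that of $\Hom(W_{k-1},W_k)$. So the normal bundle of every fixed component has Euler class with leading term $\alpha(a)^{d'}(-\alpha(a))^d$.

The attracting normal bundle of $Y^A$ for the pair $(B,B_-)$ has the same leading term. The off-diagonal restrictions of stable envelopes have lower order in $a$. By the localization formula, $(\Stab_B\otimes\Stab_{B_-})^{-1}[\widetilde\cH]$ therefore tends to $[\widetilde\cH^A]$, when complex orientations are used.

The fixed locus is given by
\[
yI_2\subset I_2'\subset I_2,\qquad yI_1'\subset I_1\subset I_1' .
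\]
Let $N^{n',n}$ be the variety of ideals $yI\subset I'\subset I$ of colengths $n',n$. We claim that
\begin{equation}\label{groj}
N(z):=\sum z^{n'-n}[N^{n',n}]=\exp\Big(\ep_2\sum_{n>0}\frac{(-z)^n}{n}P_{-n}\Big).
\end{equation}
Since $[\ell]=-\ep_2$, the terms on both sides are $(n+n')$-dimensional cycles of pairs $I'\subset I$ with $I/I'$ supported on $\ell$. By semismallness of the Hilbert--Chow map, the pairs for which $\mathcal O/I$ meets $\ell$ form a set of smaller dimension. On the complement, the identity reduces to the case $I=\mathcal O$. This is the formula of Grojnowski and Nakajima for the classes $[S^n\ell]$ \cite[Ch.~9]{Na}.

After inserting the polarization signs, the limit of $\sum z^{d'-d}[\widetilde\cH]$ is, up to the sign of $z$,
\[
N^{(2)}(-z)\,N^{(1)}(z^{-1})^t
=\exp\Big(\ep_2\sum_{n>0}\frac{z^n}{n}P^{(2)}_{-n}\Big)\exp\Big(\ep_2\sum_{n>0}\frac{z^{-n}}{n}P_n^{(1)}\Big).
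\]
Taking the component in $M(\Lambda)$ replaces $P^{(1)}_n$ by $b_n(\lambda)/\ep_1$ and $P^{(2)}_{-n}$ by $-b_{-n}(\lambda)/\ep_1$. The result is \eqref{vertex}.
\end{proof}

\subsection{The general case}\label{secGen}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Write $E_\lambda(z)=E_j(z)\otimes E_j^\perp(z)$ according to $F=F^j\otimes F^{j\perp}$. For $j\ne i$ both $E_j$ and $\sH_j$ are the identity. By Proposition~\ref{rank1} and Theorem~\ref{BFN}(2), there is a sign $\varsigma$ with $\sH_i^{m',m}=\varsigma^{m'-m}E_i^{m',m}$. By Proposition~\ref{levi}, the operator $\varsigma^{d'-d}\sH_\lambda^{d',d}$ satisfies the hypotheses of Lemma~\ref{rigid}. Hence $\sH_\lambda(z)=E_\lambda(z)$.

A representative of $w\in W$ maps $\cH_\lambda$ to $\cH_{w\lambda}$ and commutes with $\cW$. So $\sH_{w\lambda}(z)$ is also a degenerate field of type $\lambda$. Its vacuum coefficient is $1$ because $\cH^{0,0}_\nu$ is a point.

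It remains to prove that such a field is unique. The Frenkel--Zhu bimodule of $\mathbb L_\lambda$ is the Whittaker reduction of $V_\lambda\otimes U(\g)$ \cite[\S8]{Ar2}. By \cite[Theorem 4.6]{Ko}, its fibre over the generic central character $\Lambda$ contains the character $\Lambda+\nu$ with multiplicity $\dim V_\lambda[\nu]=1$. For irreducible modules, this multiplicity bounds the dimension of the space of intertwining operators \cite{Li2}.
\end{proof}

\section{Representation-theoretic form of the curve counts}\label{sec4}

In this section the equivariant parameters are very general complex numbers. This is enough, because the coefficients of all our series are rational functions of them.

\subsection{Correlation functions}

Let $\widehat M_\Lambda$ be the Verma module over $\widehat\g$ of level $\kappa-h$, with highest vector $v_\Lambda$. For $\nu\in W\lambda$ there is a nonzero intertwining operator $\mathbb V_\lambda\otimes\widehat M_\Lambda\to\widehat M_{\Lambda+\nu}\{z\}$, unique up to scale \cite[Lecture 3]{EFK}. Its values $\Phi_\nu(v,z)$ on $v\in V_\lambda$ satisfy
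\[
[X_n,\Phi_\nu(v,z)]=z^n\Phi_\nu(Xv,z),\qquad
\kappa\,\partial_z\Phi_\nu(v,z)=\sum_s:\!X^s(z)\Phi_\nu(X_sv,z)\!:,
\]
where $X^s$ and $X_s$ are dual bases of $\g$. Let $\chi_t$ be the functional on an affine Verma module which equals $1$ on the highest vector and transforms under the negative nilpotent subalgebra by the character $f_{\alpha_j,0}\mapsto1$, $e_{\theta,-1}\mapsto t$. Put
\[
\psi_p(v_1\otimes\dots\otimes v_l)=\chi_t\big(\Phi_{\nu_l}(v_l,z_l)\cdots\Phi_{\nu_1}(v_1,z_1)v_\Lambda\big).
\]

\begin{proposition}\label{eqn}
The function $\psi_p$ satisfies \eqref{big}.
\end{proposition}

\begin{proof}
Differentiate in $z_k$. Move the nonnegative modes of $X^s(z_k)$ to the right and the negative modes to the left. The commutators give the terms $\Omega^{km}/(z_k-z_m)$. At the left end we get $tf_\theta^{(k)}$. At the right end we get $z_k^{-1}\Lambda^{(k)}$, and terms $z_k^{-1}e_\alpha^{(k)}$ in which $v_\Lambda$ is replaced by $f_{\alpha,0}v_\Lambda$. Moving $f_{\alpha,0}$ back to the left turns these into $z_k^{-1}\big(e^{(k)}-\sum_\alpha f_\alpha e_\alpha^{(k)}\big)$.
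\end{proof}

\begin{lemma}\label{nonzero}
If $v^-\in V_\lambda$ is the lowest vector, then $\chi_0(\Phi_\nu(v^-,z)v_\Lambda)\neq0$.
\end{lemma}

\begin{proof}
Take $l=1$ and $t=0$. Then $\psi_p$ is a power of $z$ times a covector $\xi$. This covector is nonzero on $V_\lambda[\nu]$ and is supported on weights $\eta\le\nu$. Put $r(\eta)=(\Lambda+\rho+\eta/2,\eta)$. Equation \eqref{big} says that
\[
(r(\nu)-r(\eta))\,\xi(v)=\xi(ev)\qquad\text{for }v\in V_\lambda[\eta].
\]
Once $\xi$ is fixed on $V_\lambda[\nu]$, this determines $\xi(v^-)$ as a rational function of $\Lambda$. Let $m$ be the height of $\nu$ above the lowest weight. For $\Lambda=N\rho$ and $N\to\infty$ we find $\xi(v^-)\sim\xi(e^mv^-)/(N^mm!)$. The component of $e^mv^-$ in $V_\lambda[\nu]$ is nonzero, because the $e_{\alpha_j}$ have nonnegative matrices in the canonical basis \cite[Theorem 22.1.7]{Lu}. So the rational function is nonzero.
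\end{proof}

\subsection{Drinfeld--Sokolov reduction}

We perform the reduction with respect to $\mathfrak n_-$, which we identify with the usual choice by an inner automorphism. Let $C(\widehat M_\Lambda)=\widehat M_\Lambda\otimes\bigwedge^{\infty/2}$ be the semi-infinite complex of the loop algebra of $\mathfrak n_-$, with character $f_{\alpha_j,n}\mapsto\delta_{n,0}$. It is a spectral flow twist of the standard Drinfeld--Sokolov complex \cite[\S2.1]{AF}. Its cohomology is the Verma module $M(\Lambda)$ \cite{Ar1}. The highest vector is the class of $v_\Lambda\otimes|0\rangle$, where $|0\rangle$ is the ghost vacuum killed by the zero modes of the dual ghosts. The conformal grading is induced by the usual energy grading of the complex.

\begin{proposition}\label{DS}
The operator $\Phi_\nu(v^-,z)\otimes1$ is a map of complexes. On cohomology it induces $\sH_\nu(z)$, up to a nonzero constant and a power of $z$.
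\end{proposition}

\begin{proof}
Tensor the affine intertwining operator with the vertex operators of the ghosts. This gives an intertwining operator of Drinfeld--Sokolov complexes which is compatible with the differentials. By \cite{Li1} it remains one when the last two modules are twisted by spectral flow and Li's operator $\Delta(z)$ is applied to the first argument. On cohomology we get an intertwining operator $\mathbb L_\lambda\otimes M(\Lambda)\to M(\Lambda+\nu)\{z\}$.

The highest vector of $\mathbb L_\lambda$ is represented by $v^-\otimes1$, on which $\Delta(z)$ acts by a power of $z$. So $\Phi_\nu(v^-,z)\otimes1$ induces a degenerate field of type $\lambda$. By Theorem~\ref{thmA} and the uniqueness in its proof, this field is a multiple of $\sH_\nu(z)$. Its vacuum coefficient is $\chi_0(\Phi_\nu(v^-,z)v_\Lambda)$, which is nonzero by Lemma~\ref{nonzero}.
\end{proof}

The functional $\chi_t\otimes\langle0|$ vanishes on coboundaries, because $\chi_t$ transforms under the modes $f_{\alpha,n}$ with $n\le0$ by the character of the reduction. Let $\omega_t$ be the induced functional on $M(\Lambda)$.

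\begin{proposition}\label{whit}
One has $\omega_t=\sum_d\beta_dt^d\int_{\U^d}$, where $\beta_1\in\CC(\ep_1,\ep_2)$ is nonzero and $\beta_d=\pm\beta_1^d$.
\end{proposition}

\begin{proof}
The generators of $\cW$ are normally ordered differential polynomials in the ghost-corrected currents $\widehat X$, $X\in\mathfrak b$ \cite[Ch.~15]{FBZ}. These currents form an affinization of $\mathfrak b$, and $\widehat e_\alpha$ has conformal weight $1+\mathrm{ht}\,\alpha$. On $C(\widehat M_\Lambda)$, the mode $W^{(k)}_{-n}$ is a sum of products of their modes with total index $-n$. Reorder each product so that the negative modes stand on the left. This preserves its $\h$-weight.

The functional $\chi_t\otimes\langle0|$ is killed by every negative mode except $\widehat e_{\theta,-1}$, which acts by $t$. So for $n>0$ only monomials whose $\h$-weight has height at least $h-1$ contribute. The only such monomial of conformal weight at most $h$ is $\widehat e_\theta$ itself. It occurs in $W^{(r)}$ with a nonzero coefficient, because the linear terms of the generators span the centralizer of $e$.

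Thus $\omega_t\circ W^{(k)}_{-n}=0$ for $n>0$, except that $W^{(r)}_{-1}$ acts by a nonzero multiple of $t$. On a Verma module these conditions determine a functional from its value on the highest vector. Now compare with Theorem~\ref{BFN}(4).
\end{proof}

\subsection{Identification}\label{secId}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Propositions~\ref{DS} and \ref{whit}, $\psi_p(v^-)$ equals
\begin{equation}\label{almost}
\sum_d\beta_dt^d\int_{\U^d}\sH_{\nu_l}(z_l)\cdots\sH_{\nu_1}(z_1)|0\rangle
\end{equation}
up to a nonzero constant and powers of the $z_k$. Part (1) follows from Proposition~\ref{eqn}, with $c=\beta_1^{-1}$, once we know that $\beta_d=\beta_1^d$.

To see this, take $l=1$ and $\nu=\lambda$. Then \eqref{almost} is $\sum_d\beta_d(\varsigma tz)^d\vol_d$, where $\vol_d$ is the equivariant volume of $\overline{\cH}{}^{d,0}_\lambda$. Equation \eqref{big} has the form $\kappa z\partial_z\psi=\psi\circ(Q+tzf_\theta)$ with $Q$ independent of $\kappa$. Our solution belongs to a simple eigenvalue of $Q$. Solving order by order in $z$, we can write it as $\xi(z)\exp\big(\kappa^{-1}\int\gamma(z)\,dz/z\big)$, where the coefficients of the series $\xi$ and $\gamma$ are regular at $\kappa=0$. So the coefficients of the logarithm of \eqref{almost} have at most simple poles at $\kappa=0$.

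The coefficient of $z$ does have a pole. Indeed, the left and right eigenvectors of $Q$ are the covector $\xi$ of Lemma~\ref{nonzero} and the highest vector $v_\lambda$, so the residue is a nonzero multiple of $\xi(f_\theta v_\lambda)$. As in that lemma, its leading term is a nonzero multiple of the coefficient of $v_\lambda$ in
\[
e^{h-1}f_\theta v_\lambda=\big((\ad e)^{h-1}f_\theta\big)v_\lambda .
\]
The positivity used there, applied to the adjoint representation, shows that $(\ad e)^{h-1}f_\theta$ is a nonzero multiple of a combination of all simple coroots with positive coefficients. So this coefficient is nonzero. It follows that
\[
\beta_d\vol_d\sim(\beta_1\vol_1)^d/d!\qquad\text{as }\ep_1\to0 .
\]
Take $\ep_1,\ep_2$ negative, and $a+\ep_2\lambda$ real and small compared with $\ep_2$. Then all nonconstant homogeneous functions on $\U^d$ have negative weight, so $\vol_d\geq0$. Hence $\beta_d=\beta_1^d$.

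For part (2) put $t=0$. The component of $\Phi_{\nu_l}\cdots\Phi_{\nu_1}$ between the lowest energy subspaces is a $\g$-homomorphism $V\otimes M_\Lambda\to M_{\Lambda+\mu}$, where $M_\Lambda$ denotes the Verma module over $\g$. For generic $\Lambda$, the space of such homomorphisms is identified with $V[\mu]^*$ by the matrix element between highest vectors. That matrix element is $\psi_p|_{V[\mu]}$. Hence $\psi_p(v^-)$ is a linear function of $\psi_p|_{V[\mu]}$ which does not depend on $p$ or $z$.

Now restrict \eqref{big} to $V[\mu]$. The term $e^{(k)}$ drops out, since $\psi_p$ vanishes on higher weights. On a tensor of weights $\eta_1,\dots,\eta_l$ we have
\begin{align*}
-\sum_{\alpha>0}f^{(k)}_\alpha e_\alpha^{(k)}&=\big(\rho+\tfrac12\eta_k,\eta_k\big)-\tfrac12(\lambda_k,\lambda_k+2\rho),\\
\frac{z_k\Omega^{km}}{z_k-z_m}-\sum_{\alpha>0}e_\alpha^{(k)}f_\alpha^{(m)}&=\frac{z_k\Omega^{km}_-+z_m\Omega^{km}_+}{z_k-z_m}+\tfrac12(\eta_k,\eta_m).
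\end{align*}
Multiplying by powers of the $z_k$ removes the constants $\frac12(\lambda_k,\lambda_k+2\rho)$. Transposition by the contravariant form exchanges $\Omega_+$ and $\Omega_-$, and we obtain \eqref{KZ}.
\end{proof}

\begin{example}
For $G=PGL_2$, $l=1$ and $\nu=\lambda$, solving \eqref{big} gives
\[
Z_p=\sum_{d\geq0}\frac{(\ep_2^2\,tz)^d}{\prod_{m=1}^d(-m\ep_1)\,(\alpha(a)-m\ep_1)} .
\]
The denominator is the product of the weights of the affine space of based quasimaps $\PP^1\to\PP^1$ of degree $d$. So we recover Givental's $J$-function of $\PP^1$, which checks the normalizations of $\kappa$ and $\Lambda$.
\end{example}

\appendix
\section{A rigidity lemma for Fock spaces}\label{app}

Let $E^{d',d}$ be the component of $E_\lambda(1)$ from degree $d$ to degree $d'$. Define $E_j^{m',m}$ in the same way from the factor $E_j$ on $F^j$.

\begin{lemma}\label{rigid}
Let $K$ be an $\FF$-linear operator from degree $d$ to degree $d'$ in $F$. Suppose that for every $j$ it has the form
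\begin{equation}\label{Cj}
K=\sum_{m',m}E_j^{m',m}\otimes C_j^{m',m},
\end{equation}
and that its vacuum coefficient in $F^{j\perp}$ is $E_j^{d',d}$. Then $K=E^{d',d}$.
\end{lemma}

\begin{proof}
Realize $F$ as the polynomials in variables $u_n\in\h$ of degree $n>0$, with $b_{-n}(\xi)=(\xi,u_n)$. Replace an operator by its symbol, which is its value on $\exp\sum_n(u_n,v_n)/\kappa n$ for a second set of variables $v_n\in\h$. Then $E^{d',d}$ is the part of bidegree $(d',d)$ of
\[
E(u,v)=\exp\sum_{n>0}\frac{(u_n,v_n)+(\lambda,u_n)-(\lambda,v_n)}{\kappa n}.
\]
The symbol $E_j$ is obtained by projecting all variables orthogonally to $\CC\alpha_j$. Condition \eqref{Cj} says that $K$ is a combination of the $E_j^{m',m}$ whose coefficients are invariant under translations of the variables along $\alpha_j$. The nonzero $E_j^{m',m}$ are linearly independent over such coefficients.

Restrict all variables to the line $\CC\alpha_i$. Then every monomial of bidegree $(d',d)$ occurs in $E^{d',d}$. Indeed, its coefficient is a polynomial in $1/\kappa$ whose leading term comes from the linear part of the exponent. Every integer $d'\geq2$ has a partition which avoids any given part. Hence:
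\begin{quote}
$(*)$ If $d'\ge2$, then $E^{d',d}$ restricted to $\CC\alpha_i$ stays nonzero when any one variable $u_n$ is set to zero. The same holds for $d\geq2$ and $v_n$.
\end{quote}

Let $J$ be a connected subdiagram containing $i$, and let $\h_J$ be the span of its roots. Let $\mathcal S_J^{d',d}$ be the space of polynomials of bidegree $(d',d)$ in $u_n,v_n\in\h_J$ which satisfy \eqref{Cj} for all vertices of $J$. We claim that
\[
\mathcal S_J^{d',d}=\FF\cdot E^{d',d}|_{\h_J}\qquad\text{if }(d',d)\ne(1,1).
\]
This is clear for $J=\{i\}$. Assume it for $J$, and add a neighbouring vertex $j$. Write
\[
u_n=\bar u_n+s_n\alpha_j,\qquad v_n=\bar v_n+t_n\alpha_j,\qquad \bar u_n,\bar v_n\in\h_J .
\]
Let $K\in\mathcal S^{d',d}_{J\cup\{j\}}$ with $(d',d)\ne(1,1)$. After subtracting a multiple of $E^{d',d}$ we may assume that $K$ vanishes at $s=t=0$. Suppose that $K\ne0$, and let $K_0$ be its part of lowest order in $s,t$.

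For $k\in J$, the coordinates $s,t$ are invariant under translations along $\alpha_k$. By the linear independence noted above, the lowest order terms in \eqref{Cj} for the vertex $k$ cannot cancel. So the coefficient of every monomial in $s,t$ in $K_0$ lies in $\mathcal S_J$.

The linear forms $\xi_n=(\alpha_j,\bar u_n)$ and $\eta_n=(\alpha_j,\bar v_n)$ are nonzero, because $j$ is adjacent to $J$. Since $(\lambda,\alpha_j)=0$, condition \eqref{Cj} for $j$ makes $K$ a polynomial in the products $(\xi_n+2s_n)(\eta_n+2t_n)$, with coefficients polynomial in $\bar u,\bar v$. Therefore
\[
K_0=\sum_\pi c_\pi(\bar u,\bar v)\prod_{n\in\pi}(\eta_ns_n+\xi_nt_n),
\]
where $\pi$ runs over nonempty partitions of a fixed length. Choose $\pi$ with $c_\pi\ne0$. The coefficient of $\prod_{n\in\pi}t_n$ is
\[
c_\pi\prod_{n\in\pi}\xi_n\in\mathcal S_J^{d',d-|\pi|}.
\]
It is nonzero, and it vanishes at $\bar u_n=0$ for each part $n$ of $\pi$. By the induction hypothesis and $(*)$, this forces $d'=1$. The coefficient of $\prod_{n\in\pi}s_n$ forces $d=1$ in the same way. This contradiction proves the claim.

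Return to the operator $K$ of the lemma. If $(d',d)\ne(1,1)$, the claim shows that $K$ is a multiple of $E^{d',d}$. Restricting to $\CC\alpha_i$ shows that the multiple is $1$.

If $(d',d)=(1,1)$, then $R=K-E^{1,1}$ is a bilinear form on $\h$ with $R(\alpha_j,\alpha_j)=0$ for all $j$. For $j\ne i$, condition \eqref{Cj} writes $R$ as a multiple of $(\alpha_j,u_1)(\alpha_j,v_1)$ plus a form invariant along $\alpha_j$. The multiple vanishes because $R(\alpha_j,\alpha_j)=0$. So $\alpha_j$ lies in the left and right kernels of $R$ for all $j\neq i$. Since $R(\alpha_i,\alpha_i)=0$ as well, $R=0$.
\end{proof}

\end{document}
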